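\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\oy}{\overline{y}}
\newcommand{\oX}{\overline{X}}

\title{Global approximate and exact controllability of Boussinesq flows\\ by heating in an arbitrary open set}
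\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the viscous Boussinesq system on the torus of dimension $d=2$ or $d=3$, controlled only by a heat source in an arbitrary nonempty open set. We prove that any initial state can be steered, in any time, exactly onto any smooth trajectory with the same horizontal momentum. We also prove global approximate controllability by means of $2d+4$ explicit, time-independent heating profiles that depend only on the control region. The horizontal momentum is conserved, and it is the only obstruction in both problems.
\end{abstract}

\section{Introduction}
We study to what extent an incompressible fluid can be controlled by heating and cooling a small part of it. Buoyancy turns temperature into a force, but this force is always vertical, and the temperature is carried by the very flow that one wants to influence. Nersesyan and Rissel \cite{NR} proved that a heat source nevertheless gives global approximate controllability, provided that the flow is planar and the heated region contains a horizontal strip winding around the torus. In this article, the strip is replaced by any open set and three-dimensional flows are admitted. In this generality we also strengthen the conclusion in two ways: finitely many fixed actuators suffice for approximate controllability, and a smooth heat source gives exact controllability to trajectories.

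\subsection{The main controllability problems}
Let $d\in\{2,3\}$, $\T^d=\R^d/2\pi\mathbb{Z}^d$, and $\nu,\tau,T>0$. The last basis vector $e_d$ is called vertical, and we write $x=(x',x_d)$ and $u=(u',u_d)$. The velocity $u$, temperature $\theta$, and pressure $p$ solve
\begin{equation}\label{eq:B}
\begin{gathered}
\partial_t u-\nu\Delta u+(u\cdot\nabla)u+\nabla p=\theta e_d+\Phi_{\rm ext},\quad \nabla\cdot u=0,\quad u(\cdot,0)=u_0,\\
\partial_t\theta-\tau\Delta\theta+u\cdot\nabla\theta=\eta+\psi_{\rm ext},\quad \theta(\cdot,0)=\theta_0 .
\end{gathered}
\end{equation}
The forces $\Phi_{\rm ext}$ and $\psi_{\rm ext}$ are given, and $\Phi'_{\rm ext}$ has zero spatial average. The only control is $\eta$. It must be supported in a prescribed nonempty open set $\omega\subset\T^d$.

No control can change the \emph{horizontal momentum} $\int_{\T^d}u'\dd x$. Subject to this constraint, we ask whether every state can be approached at time $T$, and whether every uncontrolled trajectory can be joined exactly.

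\subsection{Finite-dimensional controls}
For the first question, we use controls of the form
\begin{equation}\label{eq:fd}
\eta(x,t)=\sum_{l=1}^{2d+4}\gamma_l(t)\zeta_l(x),\qquad \gamma_l\in\Cc((0,T)),
\end{equation}
with the following actuators. After a translation, $0\in\omega$. Put $\cO_j=\{|x|<j\ell\}$, where $\ell\in(0,\pi/7)$ is so small that $\cO_7\subset\omega$. For $j=1,\dots,6$, fix a radial function $\chi_j\in\Cc(\cO_{j+1};[0,1])$ equal to one on $\cO_j$. Let $q_j=-x_jx_d$ for $j<d$ and $q_d=x_1^2/2$. Then $\zeta_1,\dots,\zeta_{2d+4}$ are the functions
\begin{equation}\label{eq:act}
\begin{gathered}
\Delta(\chi_6q_1),\dots,\Delta(\chi_6q_d),\qquad \Delta(\chi_5\ee^{-|x|^2}),\qquad \Delta(\chi_4\ee^{-|x|^2}),\\
\chi_1,\qquad \chi_1x_1,\dots,\chi_1x_d,\qquad \chi_1|x|^2 .
\end{gathered}
\end{equation}

\subsection{Notations}
For $k\in\mathbb{Z}$, let $\bH^k$ be the space of pairs $X=(u,\theta)\in H^k(\T^d;\R^d\times\R)$ with $\nabla\cdot u=0$, with norm $\|\cdot\|_k$. Let $\bH^k_0$ be the subspace on which $\int u'\dd x=0$. The intersections over all $k$ are $\bH^\infty$ and $\bH_0^\infty$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. A vector field $v$ is identified with the pair $(v,0)$. We write $\nabla'$ and $\Delta'$ for the horizontal gradient and Laplacian, and $D\varphi=\nabla\varphi+(\nabla\varphi)^{\top}$. The Leray projection $\PP$ is taken to preserve averages. With
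\[
AX=(-\nu\Delta u-\PP(\theta e_d),-\tau\Delta\theta),\qquad B(X_1,X_2)=(\PP(u_1\cdot\nabla)u_2,\;u_1\cdot\nabla\theta_2),
\]
and $F=(\PP\Phi_{\rm ext},\psi_{\rm ext})$, the system \eqref{eq:B} reads
\[
\cN(X):=\partial_tX+AX+B(X,X)=F+(0,\eta),\qquad X(0)=X_0 .
\]
The letter $R$ always denotes a symmetric matrix field, and
\[
\cG(R,\zeta,\eta)=(\PP(\nabla\cdot R+\zeta e_d),\eta).
\]

\subsection{Main results}
\begin{thrm}\label{thm:approx}
Let $d\in\{2,3\}$, let $\omega\subset\T^d$ be open and nonempty, and let the actuators be given by \eqref{eq:act}. Let $\nu,\tau,T,\varepsilon>0$, an integer $r\geq d-2$, a force $F\in L^2((0,T);\bH_0^{\max\{r,2\}})$, and states $X_0,X_T\in\bH^r$ with the same horizontal momentum be given. There is a control of the form \eqref{eq:fd} for which \eqref{eq:B} has a unique solution
\begin{equation}\label{eq:class}
X\in C([0,T];\bH^r)\cap L^2((0,T);\bH^{r+1}),
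\end{equation}
and this solution satisfies $\|X(T)-X_T\|_r<\varepsilon$.
\end{thrm}

\begin{thrm}\label{thm:exact}
Let $d,\omega,\nu,\tau,T,r$ be as above, and let $F\in C^\infty([0,T];\bH_0^\infty)$. Let $\oX$ be a smooth solution to $\cN(\oX)=F$ on $[T_0,T]$ for some $T_0\in(0,T)$. For every $X_0\in\bH^r$ with the same horizontal momentum as $\oX$, there is $\eta\in\Cc(\omega\times(0,T))$ for which \eqref{eq:B} has a unique solution in the class \eqref{eq:class}, and
\[
X(T)=\oX(T).
\]
\end{thrm}

In particular, if $F=0$, every state with zero horizontal momentum can be brought exactly to rest and to zero temperature in arbitrarily short time. For $d=3$, the absence of blow-up on $[0,T]$ is part of both statements. The main theorem of \cite{NR} follows from Theorem~\ref{thm:approx} by taking $d=2$ and a strip for $\omega$.

\begin{rmrk}
Neither theorem treats domains with walls. We also do not claim that $2d+4$ is the least possible number of actuators.
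\end{rmrk}

\subsection{Related literature and outline}
Earlier work falls into three groups.

1) When all equations are controlled, global controllability is obtained by Coron's return method \cite{C96}. See \cite{CF} for the Navier--Stokes system on closed surfaces, and \cite{FI99,CS} for the Boussinesq system.

2) When components of the control are missing, local results for the Boussinesq system are given in \cite{FGIP,Ca,HS}. Global results with a localized temperature control alone are those of \cite{NR} on $\T^2$ and of Rissel \cite{R1} in a planar channel. Both are approximate, and both require a strip. For the Navier--Stokes system, Coron and Lissy \cite{CL} proved local null controllability in three dimensions with one scalar force. The recent preprints of Liao, L\"u, Wang, and Zhang \cite{LLWZ} and of Huang, Liu, and Zhuo \cite{HLZ} prove global results with one scalar force, even with no-slip walls. In \eqref{eq:B}, one must in addition steer the temperature outside $\omega$, which acts back on the velocity.

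3) Controllability by finitely many Fourier modes goes back to Agrachev and Sarychev \cite{AS}. For the planar Boussinesq system with such modes in the temperature equation, see \cite{FGRT,GHM}. Agrachev \cite{A} asked whether finite-dimensional controls can be localized in space. The localized actuators of \cite{NR0,NR} depend on time. Rissel \cite{R2} obtained finite-dimensional controls in an arbitrary region of $\T^2$ for the Boussinesq system, with controls in both the velocity and the temperature equations. For the Navier--Stokes system, see also the preprint \cite{P}, whose method we have not been able to compare with ours.

Our proofs have three ingredients.

a) The actuators \eqref{eq:act} generate every heat source in a smaller ball. We use the scaling and saturation method of \cite{AS,GHM}, and the bracket of two temperature profiles is of the kind used in \cite{FGRT,GHM}. The nested supports in \eqref{eq:act} make the saturation work in physical space.

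b) A heat source acts as a vertical force, by a shift of the temperature as in \cite{NR}. Quadratic interactions of the resulting velocities produce the divergence of any localized symmetric stress. Our explicit identity for this is inspired by the axisymmetric flows and the algebraic solvability in \cite{CL}.

c) The linearized problems are controllable by stresses, vertical forces, and heat sources. For exact controllability, the stress is replaced by fast oscillations on successively shorter time intervals, with a superlinear decay of the error. Averaging of quadratic terms, followed by such an iteration, is also the strategy of \cite{LLWZ} for the Navier--Stokes system.

\paragraph{Outline of the paper.} Section~\ref{sec:lin} contains the identity from b) and the two linear results. Section~\ref{sec:main} treats the nonlinear system: short-time approximate controllability in Sections~\ref{ss:jump} and~\ref{ss:sat}, local exact controllability in Section~\ref{ss:loc}, and the main theorems in Section~\ref{ss:end}.

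\section{Controls for linear problems}\label{sec:lin}

\subsection{Preliminary constructions}
\subsubsection{Velocities generated by buoyancy}
Let $\cV=\{\PP(\zeta e_d)\mid\zeta\in\Cc(\cO_4)\}$. Since $v=\PP(\zeta e_d)$ differs from $\zeta e_d$ by a gradient,
\begin{equation}\label{eq:lamb}
(v\cdot\nabla)v=\tfrac12\nabla|v|^2+(v\cdot\nabla\zeta)e_d-v_d\nabla\zeta .
\end{equation}
If $\zeta=\Delta\phi$, then $v$ is given by the local expression
\[
\Upsilon\phi:=\Delta\phi\,e_d-\nabla\partial_d\phi,\qquad\text{with}\quad(\Upsilon\phi)_d=\Delta'\phi .
\]

\begin{lmm}\label{lem:alg}
There are $v_1,\dots,v_J\in\cV$ with $B(v_j,v_j)\in\cV$, and linear differential operators $R\mapsto\xi_j$ and $R\mapsto\zeta_R$ with smooth coefficients, such that for every symmetric $R\in\Cc(\cO_1)$ the fields $w_j=\Upsilon\xi_j\in\cV$ satisfy
\begin{equation}\label{eq:alg}
\PP\nabla\cdot R+\sum_{j=1}^J\big(B(v_j,w_j)+B(w_j,v_j)\big)=\PP(\zeta_Re_d).
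\end{equation}
\end{lmm}
\begin{proof}
Write $f\simeq\tilde f$ if $\PP(f-\tilde f)\in\cV$. For $q\in\Cc(\cO_4)$, we have $qe_d\simeq0$ and $\nabla'q=\nabla q-\partial_dq\,e_d\simeq0$. Thus \eqref{eq:lamb} gives, for $\phi,\xi\in\Cc(\cO_4)$,
\begin{gather}
B(\Upsilon\phi,\Upsilon\phi)\simeq-\Delta'\phi\,\nabla'\partial_d^2\phi,\label{eq:quad}\\
B(\Upsilon\phi,\Upsilon\xi)+B(\Upsilon\xi,\Upsilon\phi)\simeq\Gamma(\phi,\xi):=\partial_d^2\xi\,\nabla'\Delta'\phi-\Delta'\xi\,\nabla'\partial_d^2\phi .\label{eq:pol}
\end{gather}
The vertical force discarded in \eqref{eq:pol} is a bilinear differential expression in $(\phi,\xi)$.

\paragraph{Step 1. Axisymmetric fields.} Let $\mathcal S$ be the span of the polynomials $x_d^a|x'-c'|^{2b}$ with $a,b\in\{0,1,2\}$ and $|c'|<\ell$. Choose a basis $P_1,\dots,P_J$ among these polynomials, and denote the corresponding centers by $c_j=(c_j',0)$. Put
\[
\phi_j=\chi_2(\cdot-c_j)P_j\in\Cc(\cO_4),\qquad v_j=\Upsilon\phi_j .
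\]
Then $\phi_j=P_j$ on $\cO_1$. Moreover, $\Delta'\phi_j$ and $\partial_d^2\phi_j$ are smooth functions $f_1$ and $f_2$ of $(\varsigma,x_d)$, where $\varsigma=|x'-c_j'|^2$. Hence $f_1\nabla'f_2=\nabla'q$ with $q=-\int_\varsigma^\infty f_1\partial_\varsigma f_2\in\Cc(\cO_4)$. By \eqref{eq:quad}, $B(v_j,v_j)\in\cV$.

\paragraph{Step 2. Representation of the stress.} Let $i<d$, and let $S$ be a symmetric traceless matrix of size $d-1$. Differentiating with respect to $c'$ shows that $\mathcal S$ contains the four polynomials appearing in the formulas
\begin{align*}
\Gamma(x_i|x'|^2,\xi)&=(2d+2)\,\partial_d^2\xi\,e_i,&\Gamma(x_dx_i|x'|^2,\xi)&=(2d+2)\,x_d\,\partial_d^2\xi\,e_i,\\
\Gamma(x_d^2x_i,\xi)&=-2\Delta'\xi\,e_i,&\Gamma(x_d^2\,Sx'\cdot x',\xi)&=-4\Delta'\xi\,Sx'.
\end{align*}
(For the last one, note that $S:\nabla'^2|x'|^4=8Sx'\cdot x'$.) Furthermore,
\[
2\partial_d\xi\,e_i=\partial_d^2(x_d\xi)e_i-x_d\,\partial_d^2\xi\,e_i,\qquad 2S\nabla'\xi=\sum_{i<d}\Delta'\big((Sx')_i\,\xi\big)e_i-\Delta'\xi\,Sx'.
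\]
Split the horizontal block of $R$ into its trace and its traceless part. Then the horizontal part of $\nabla\cdot R$ is a sum of terms $\partial_d\xi\,e_i$, $S\nabla'\xi$, and $\nabla'\xi$, where each $\xi$ is a linear combination of entries of $R$. Consequently, $\nabla\cdot R\simeq-\sum_j\Gamma(P_j,\xi_j)$, where the $\xi_j$ are linear combinations of entries of $R$ with polynomial coefficients. Since $\phi_j=P_j$ on $\cO_1$, \eqref{eq:pol} yields \eqref{eq:alg}. Every vertical force discarded in this step depends on $R$ through a linear differential operator.
\end{proof}

\subsubsection{A flushing flow}\label{ss:flush}
Fix a radial $\zeta_*\in\Cc(\cO_{1/4})$ with integral one, and set $y_c=\PP(\zeta_*(\cdot-c)e_d)\in\cV$ for $c\in\cO_{1/4}$. Let $G$ be the Green function of the torus, $\Delta G=\delta_0-(2\pi)^{-d}$. By the mean value property,
\begin{equation}\label{eq:green}
y_c(x)=-\nabla\partial_dG(x-c)\quad\text{for }x\notin\cO_{1/2}.
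\end{equation}
For $a\in\R^d\setminus\{0\}$, the function $a\cdot\nabla\partial_dG$ is analytic on the connected set $\T^d\setminus\{0\}$. It is unbounded near $0$, as one sees from the Newton kernel. Therefore
\begin{equation}\label{eq:nondeg}
a\cdot\nabla\partial_dG\ \text{ is not constant on any nonempty open set.}
\end{equation}

A \emph{horizontal rigid motion} is a field $b+\Omega x$ on $\cO_1$ with $b_d=0$, $\Omega^\top=-\Omega$, and $\Omega e_d=0$. These fields are exactly the distributional solutions to $D\varphi=0$ and $\varphi_d=0$ in $\cO_1$. We record that
\begin{equation}\label{eq:torque}
B(y_c,y_c)=\PP f_c,\quad\text{where } f_c\in\Cc(\cO_1)\text{ is orthogonal to all horizontal rigid motions.}
\end{equation}
Indeed, let $f_c$ be the sum of the last two terms in \eqref{eq:lamb}. It has zero integral because the other terms do, and $f_c\cdot\Omega(x-c)=0$ pointwise because $\zeta_*$ is radial.

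The next lemma is a variant of Coron's construction; compare \cite{C96,CF} and \cite[Lemma~2.3]{LLWZ}.

\begin{lmm}\label{lem:flush}
There is a finite sum $\oy(x,s)=\sum_ia_i(s)y_{c_i}(x)$, with $a_i\in\Cc((0,1))$ having disjoint supports, such that every integral curve of $\oy$ meets $\cO_1$ at some time $s\in(0,1)$.
\end{lmm}
\begin{proof}
Let $\mathcal U$ be the set of points that some finite composition of flows of the fields $\pm y_c$ sends into $\cO_1$. It is open and contains $\cO_1$. Let $x\notin\cO_1$ lie in its closure. By \eqref{eq:green} and \eqref{eq:nondeg}, the vectors $y_c(x)$ span $\R^d$. By the inverse function theorem, compositions of $d$ such flows send $x$ to every point of a neighborhood of $x$, so $x\in\mathcal U$. Hence $\mathcal U=\T^d$, and by compactness finitely many compositions suffice. Run these one after another, each followed by its inverse.
\end{proof}

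\subsection{The linearized inviscid problem}
\begin{thrm}\label{thm:inv}
Let $m\in\mathbb N$, $Y_0\in\bH^\infty$, $Z\in\bH_0^\infty$, and $\varepsilon>0$. There are $R,\zeta,\eta\in\Cc(\cO_1\times(0,1))$ such that the smooth solution to
\begin{equation}\label{eq:inv}
\partial_sY+B(\oy,Y)+B(Y,\oy)=\cG(R,\zeta,\eta),\qquad Y(0)=Y_0,
\end{equation}
satisfies $\|Y(1)-Y_0-Z\|_m<\varepsilon$.
\end{thrm}
\begin{proof}
On divergence-free fields, the spatial operator in \eqref{eq:inv} is $\oy\cdot\nabla$ plus an operator of order zero. Thus \eqref{eq:inv} and its adjoint are well posed in every $\bH^k$, in both time directions. The horizontal momentum is conserved. By linearity, it suffices to show that the states reachable from $Y_0=0$ are dense in $\bH_0^m$.

Let $(\varphi_1,\psi_1)\in\bH^{-m}$ annihilate these states. Let $(\varphi,\psi)\in C([0,1];\bH^{-m})\cap C^1([0,1];\bH^{-m-1})$ solve
\[
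\partial_s\varphi+(D\varphi)\oy=\nabla\varpi,\qquad\partial_s\psi+\oy\cdot\nabla\psi=0,\qquad(\varphi,\psi)(1)=(\varphi_1,\psi_1),
\]
with $\varpi$ periodic. By duality, $D\varphi$, $\varphi_d$, and $\psi$ vanish in $\cO_1\times(0,1)$. Lemma~\ref{lem:flush} gives $\psi=0$. In $\cO_1$, the field $\varphi=b(s)+\Omega(s)x$ is a horizontal rigid motion. There $\partial_s\varphi$ is a gradient, so $\Omega$ does not depend on $s$.

\paragraph{Step 1. Analytic continuation.} Fix $s$ and consider the divergence-free distribution
\[
H=\partial_s\varphi+(\oy\cdot\nabla)\varphi-(\varphi\cdot\nabla)\oy .
\]
Outside $\overline{\cO}_{1/2}$, the matrix $\nabla\oy$ is symmetric, and hence
\begin{equation}\label{eq:H1}
H=\nabla(\varpi-\varphi\cdot\oy).
\end{equation}
So $H$ is harmonic there. In the annulus $\cO_1\setminus\overline{\cO}_{1/2}$,
\begin{equation}\label{eq:H2}
H=\dot b+\Omega\oy-((b+\Omega x)\cdot\nabla)\oy .
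\end{equation}
After lifting to $\R^d$, both sides are analytic on the connected set $\R^d\setminus(\overline{\cO}_{1/2}+2\pi\mathbb Z^d)$. Therefore \eqref{eq:H2} holds on this whole set.

\paragraph{Step 2. Use of periodicity.} Since $H$ and $\oy$ are periodic, \eqref{eq:H2} implies $\nabla(\Omega k\cdot\oy)=(\Omega k\cdot\nabla)\oy=0$ outside $\overline{\cO}_{1/2}$ for all $k\in\mathbb Z^d$. Choosing $s$ with $\oy(s)\neq0$ and using \eqref{eq:nondeg}, we find $\Omega=0$. Now $H=\dot b-\nabla(b\cdot\oy)$ outside $\overline{\cO}_{1/2}$. Integrate this identity and \eqref{eq:H1} along closed coordinate lines that avoid the ball. The result is $\dot b=0$.

It follows that $\tilde\varphi=\varphi-b$ solves $\partial_s\tilde\varphi+(\oy\cdot\nabla)\tilde\varphi-(\tilde\varphi\cdot\nabla)\oy=0$ outside $\overline{\cO}_{1/2}$. It also solves this equation in $\cO_1$, where it vanishes. Hence $\tilde\varphi(s)$ is the push-forward of $\tilde\varphi(0)$ by the flow of $\oy$, and Lemma~\ref{lem:flush} gives $\tilde\varphi=0$. Thus $(\varphi_1,\psi_1)=(b,0)$ annihilates $\bH_0^m$, and the Hahn--Banach theorem completes the proof.
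\end{proof}

\subsection{The linearized viscous problem}
Let $\oX=(\overline u,\overline\theta)$ be smooth on $\T^d\times[T_0,T]$, and put $LY=AY+B(\oX,Y)+B(Y,\oX)$. Fix $\chi_0\in\Cc(\cO_1)$ equal to one on $\cO_{1/2}$.

We use the following scalar Carleman estimates. There are $\beta\in C^\infty(\T^d)$ with $0<\max\beta<2\min\beta$ and constants $C,\lambda_0\geq1$ with this property. For $h\in(0,1]$, $\lambda\geq\lambda_0$, $\rho(t)=\lambda(t^{-1}+(h-t)^{-1})$, and $\mathcal L\in\{\partial_t+\nu\Delta,\ \partial_t+\tau\Delta,\ \Delta\}$, every $f\in C^\infty(\T^d\times[0,h])$ satisfies
\begin{equation}\label{eq:carl}
\int_0^h\!\!\int_{\T^d}\ee^{-2\rho\beta}\big(\rho^3f^2+\rho|\nabla f|^2\big)\leq C\int_0^h\!\!\int_{\T^d}\ee^{-2\rho\beta}|\mathcal Lf|^2+C\int_0^h\!\!\int_{\cO_{1/2}}\ee^{-2\rho\beta}\rho^3f^2 .
\end{equation}
These are the estimates of Fursikov and Imanuvilov \cite{FI96} in the case without boundary. One takes $\beta=C_0-\exp(C_1\beta_0)$, where $\beta_0$ has no critical point outside $\cO_{1/4}$, and first $C_1$, then $C_0$ is large. The local estimates, with this dependence on $h$, can be found in \cite[Sections 3 and 7]{LL}. On the torus they are patched by a partition of unity.

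\begin{thrm}\label{thm:visc}
Let $I=[t_0,t_0+h]\subset[T_0,T]$ with $h\leq1$, and let $Y_0\in\bH_0^0$. There are $R,\zeta,\eta\in C^\infty(\T^d\times\R)$, supported in $\operatorname{supp}\chi_0\times I$, such that the solution to
\[
\partial_tY+LY=\cG(R,\zeta,\eta),\qquad Y(t_0)=Y_0,
\]
vanishes at $t_0+h$. For every $k$, one has $\|(R,\zeta,\eta)\|_{C^k}\leq \ee^{C_k/h}\|Y_0\|_0$, with $C_k$ independent of $I$ and $Y_0$.
\end{thrm}
\begin{proof}
Shift time so that $I=[0,h]$. The equation preserves $\bH_0^0$. Its adjoint in this space, for $\Psi=(\varphi,\psi)$, is
\begin{equation}\label{eq:adj}
\partial_t\varphi+\nu\Delta\varphi+(D\varphi)\overline u-\psi\nabla\overline\theta=\nabla\varpi+b(t),\qquad\partial_t\psi+\tau\Delta\psi+\overline u\cdot\nabla\psi+\varphi_d=0,
\end{equation}
where the horizontal vector $b(t)$ keeps the average of $\varphi'$ equal to zero. Define
\[
\mathfrak q(\Psi,\tilde\Psi)=\sum_{|\alpha|\leq1}\int_{\T^d}\chi_0^2\;\partial^\alpha(D\varphi,\varphi_d,\psi)\cdot\partial^\alpha(D\tilde\varphi,\tilde\varphi_d,\tilde\psi)\dd x .
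\]

\paragraph{Step 1. Observability.} Let $\Psi$ be a smooth solution to \eqref{eq:adj}, and put $W_{ij}=\partial_i\varphi_j-\partial_j\varphi_i$. Then
\begin{equation}\label{eq:W}
\partial_kW_{ij}=\partial_i(D\varphi)_{jk}-\partial_j(D\varphi)_{ik},\qquad\Delta\varphi_j=\sum_i\partial_iW_{ij}.
\end{equation}
Taking the curl in \eqref{eq:adj} and using the first identity, we see that $(\partial_t+\nu\Delta)W$ is a linear combination of the entries of $\nabla W$, $D\varphi$, and $\nabla\psi$, with smooth coefficients. Set $U=(\nabla W,\psi,\nabla\psi,D\varphi,\varphi_d)$. Differentiating once, and using the second identity in \eqref{eq:W}, we obtain
\[
|(\partial_t+\nu\Delta)\nabla W|+|(\partial_t+\tau\Delta)(\psi,\nabla\psi)|+|\Delta(D\varphi,\varphi_d)|\leq C(|U|+|\nabla U|).
\]
Apply \eqref{eq:carl} to each component of $U$ and sum. Since $\rho\geq4\lambda$, we can fix $\lambda$, independently of $I$, so that the global terms on the right are absorbed. By \eqref{eq:W}, $\int_{\cO_{1/2}}|U|^2\leq C\mathfrak q(\Psi,\Psi)$. Also, $\|\Psi\|_0\leq C\|U\|_{L^2}$, because $\|D\varphi\|^2_{L^2}=2\|\nabla\varphi\|^2_{L^2}$ and $\varphi'$ has zero average. With $\beta_+=\max\beta$ and a fixed $\beta_-\in(\beta_+/2,\min\beta)$, this gives
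\begin{equation}\label{eq:obs}
\int_0^h\ee^{-2\beta_+\rho}\|\Psi\|_0^2\dd t\leq C\int_0^h\ee^{-2\beta_-\rho}\mathfrak q(\Psi,\Psi)\dd t=:C\|\Psi\|_*^2 .
\end{equation}

\paragraph{Step 2. Pointwise bounds.} Parabolic smoothing for \eqref{eq:adj} gives
\[
\|\partial_t^j\Psi(t)\|_k\leq C(t'-t)^{-j-k/2}\|\Psi(t')\|_0,\qquad 0\leq t<t'\leq h .
\]
First take $t=0$ and average over $t'\in[h/4,3h/4]$. By \eqref{eq:obs},
\begin{equation}\label{eq:cost}
\|\Psi(0)\|_0\leq\ee^{C/h}\|\Psi\|_* .
\end{equation}
Next take $t\in(0,h)$ and average over $t'-t\in[\rho(t)^{-2}/2,\rho(t)^{-2}]$. The function $1/\rho$ is $1$-Lipschitz, so $t'<h$ and $|\rho(t')-\rho(t)|\leq2$. Hence, for some $N=N(j,k)$,
\begin{equation}\label{eq:ptw}
\|\partial_t^j\Psi(t)\|_k\leq C\rho(t)^N\ee^{\beta_+\rho(t)}\|\Psi\|_* .
\end{equation}

\paragraph{Step 3. Definition of the control.} Complete the space of smooth solutions to \eqref{eq:adj} with respect to $\|\cdot\|_*$. Every element of the completion defines a smooth solution on $(0,h)$ that obeys \eqref{eq:ptw}. By \eqref{eq:cost} and the Riesz theorem, there is an element $\hat\Psi$ with $\|\hat\Psi\|_*\leq\ee^{C/h}\|Y_0\|_0$ such that
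\[
\int_0^h\ee^{-2\beta_-\rho}\mathfrak q(\hat\Psi,\Psi)\dd t=-\langle Y_0,\Psi(0)\rangle
\]
for all smooth solutions $\Psi$. Define
\[
(R,\zeta,\eta)=\ee^{-2\beta_-\rho}\sum_{|\alpha|\leq1}(-\partial)^\alpha\Big(\chi_0^2\,\partial^\alpha(-2D\hat\varphi,\hat\varphi_d,\hat\psi)\Big).
\]
We have $2\beta_->\beta_+$ and $|\partial_t^j\rho|\leq C_j\rho^{j+1}$. Thus \eqref{eq:ptw} shows that these functions vanish to infinite order at $t=0$ and $t=h$, and that they obey the stated bounds. Finally, $\langle\cG(R,\zeta,\eta),\Psi\rangle=\ee^{-2\beta_-\rho}\mathfrak q(\hat\Psi,\Psi)$. By duality, $\langle Y(h),\Psi(h)\rangle=0$ for every $\Psi(h)\in\bH_0^\infty$, and so $Y(h)=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}
From now on, $m=\max\{r,2\}+1\geq3$, so that $F\in L^2((0,T);\bH_0^{m-1})$.

\subsection{Well-posedness and stability}
We use the standard local theory, which is the same as for the Navier--Stokes system (cf.\ \cite{Te}). For data in $\bH^r$, there is a unique local solution in the class \eqref{eq:class}. At positive times it takes values in $\bH^m$, and it is smooth if the forces are smooth. A solution in $\bH^m$ can be continued as long as its $\bH^m$ norm stays bounded. Below, solutions and approximate solutions on an interval $I$ belong to $C(I;\bH^m)\cap L^2(I;\bH^{m+1})$.

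\begin{lmm}\label{lem:stab}
There is $C_*=C_*(m,\nu,\tau)$ with the following property. Suppose that $\cN(\tilde X)=f+E_1+E_2$ on $I=[t_0,t_1]$, where $f,E_2\in L^2(I;\bH^{m-1})$ and $E_1\in L^1(I;\bH^m)$. Let $X_0\in\bH^m$, and assume that
\[
\Xi:=\exp\Big(C_*\!\int_I(1+\|\tilde X\|_{m+1})\dd t\Big)\Big(\|X_0-\tilde X(t_0)\|_m+\|E_1\|_{L^1(I;\bH^m)}+C_*\|E_2\|_{L^2(I;\bH^{m-1})}\Big)<1 .
\]
Then the solution to $\cN(X)=f$ with $X(t_0)=X_0$ exists on $I$, and $\sup_I\|X-\tilde X\|_m\leq\Xi$.
\end{lmm}
\begin{proof}
The difference $Z=X-\tilde X$ solves $\partial_tZ+AZ+B(\tilde X+Z,Z)+B(Z,\tilde X)=-E_1-E_2$. Since $m>d/2+1$,
\[
|(B(X_1,X_2),X_2)_{\bH^m}|\leq C\|X_1\|_m\|X_2\|_m^2,\qquad\|B(X_1,X_2)\|_m\leq C\|X_1\|_m\|X_2\|_{m+1}.
\]
We use the dissipation only to absorb $E_2$. As long as $\|Z\|_m\leq1$, this gives
\[
\frac{\mathrm d}{\mathrm dt}\|Z\|_m^2\leq2C_*(1+\|\tilde X\|_{m+1})\|Z\|_m^2+2\|E_1\|_m\|Z\|_m+C_*^2\|E_2\|_{m-1}^2 .
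\]
Gr\"onwall's lemma and a continuation argument finish the proof.
\end{proof}

\subsection{Displacements attainable in short time}\label{ss:jump}
A solution on $[t_0,t_1]\subset[0,T]$ is called \emph{admissible} if it solves $\cN(X)=F+(0,\sum_l\gamma_l\zeta_l)$ with $\gamma_l\in\Cc((t_0,t_1))$. Concatenations of admissible solutions are admissible.

\begin{dfntn}
Let $\cK$ be the set of $Z\in\bH^m$ with the following property. For all $t_0\in[0,T)$, $X_0\in\bH^m$, and $\varepsilon>0$, there are $t_1\in(t_0,\min\{t_0+\varepsilon,T\})$ and an admissible solution on $[t_0,t_1]$ with $X(t_0)=X_0$ and $\|X(t_1)-X_0-Z\|_m<\varepsilon$. Further, let
\[
\cJ=\{Z\in\bH^\infty\mid\R Z\subset\cK\},\qquad\cT=\{\zeta\in C^\infty(\T^d)\mid(0,\zeta)\in\cJ\}.
\]
\end{dfntn}
The set $\cK$ is closed in $\bH^m$. By concatenation, it is stable under addition. Hence $\cJ$ and $\cT$ are linear spaces, and each contains every smooth $H^m$-limit of its elements. We first show that elements of $\cJ$ may be used as additional controls.

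\begin{lmm}\label{lem:split}
Let $g\in C^\infty([t_0,t_1];\bH^\infty)$ take values in $\cJ$, and let $\cN(X)=F+g$ on $[t_0,t_1]\subset[0,T]$. For every $\varepsilon>0$, there is an admissible solution $\hat X$ with $\hat X(t_0)=X(t_0)$ and $\|\hat X(t_1)-X(t_1)\|_m<\varepsilon$.
\end{lmm}
\begin{proof}
Divide $[t_0,t_1]$ into intervals $I_k=[s_k,s_{k+1}]$ of small length $h$. On $I_k$, put $Z(t)=\int_t^{s_{k+1}}g\in\cJ$ and $\tilde X=X+Z$. Then
\[
\|\cN(\tilde X)-F\|_m=\|AZ+B(X,Z)+B(Z,X)+B(Z,Z)\|_m\leq Ch(1+\|X\|_{m+1}).
\]
Suppose that $\hat X$ is defined up to time $s_k$, and let $\epsilon_k=\|\hat X(s_k)-X(s_k)\|_m$. Since $Z(s_k)\in\cK$ and $\tilde X$ is continuous on $I_k$, we can continue $\hat X$ admissibly to a time $s_k'\in(s_k,s_{k+1})$ at which $\|\hat X-\tilde X\|_m\leq\epsilon_k+h^2$. On $[s_k',s_{k+1}]$ we use no control. Lemma~\ref{lem:stab} gives
\[
\epsilon_{k+1}\leq\ee^{CM_k}(\epsilon_k+ChM_k),\qquad M_k=\int_{I_k}(1+\|X\|_{m+1})\dd t\geq h,
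\]
provided that the right-hand side is less than one. The sum of the $M_k$ does not depend on $h$. For small $h$, induction shows that the construction reaches $t_1$ and that $\epsilon_k\leq Ch$ for all $k$.
\end{proof}

\begin{lmm}\label{lem:crit}
Let $Z\in\bH^\infty$ and $M>0$. Suppose that for all $X_*\in\bH^\infty$ and $\varepsilon>0$ there are smooth maps $X_\delta\colon[0,\delta]\to\bH^\infty$ and $g_\delta\colon[0,\delta]\to\cJ$, $\delta\in(0,1)$, such that $X_\delta(0)=X_*$ and, as $\delta\to0$,
\[
\limsup\|X_\delta(\delta)-X_*-Z\|_m\leq\varepsilon,\quad\limsup\int_0^\delta\|X_\delta\|_{m+1}\dd t\leq M,\quad\int_0^\delta\|\cN(X_\delta)-g_\delta\|_m\dd t\to0 .
\]
Then $Z\in\cK$. The same is true if instead $g_\delta=(0,\sum_l\gamma_l\zeta_l)$ with $\gamma_l\in\Cc((0,\delta))$.
\end{lmm}
\begin{proof}
Given $t_0$, $X_0$, and $\varepsilon\in(0,1)$, choose $X_*\in\bH^\infty$ with $\ee^{C_*(M+1)}\|X_0-X_*\|_m<\varepsilon$. Apply Lemma~\ref{lem:stab} on $[t_0,t_0+\delta]$ with $\tilde X=X_\delta(\cdot-t_0)$, $f=F+g_\delta(\cdot-t_0)$, and $E_2=-F$. For small $\delta$, the solution issued from $X_0$ ends within $4\varepsilon$ of $X_0+Z$. In the second case this solution is admissible. In the first case, apply Lemma~\ref{lem:split}.
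\end{proof}

In the applications of this lemma, we write $s=t/\delta$ and $X_*=(u_*,\theta_*)$. The symbol $O(\cdot)$ refers to the $\bH^m$ norm, uniformly in $s\in[0,1]$.

\subsection{Controllability with finitely many actuators}\label{ss:sat}
\begin{lmm}\label{lem:br}
The space $\cT$ contains the actuators \eqref{eq:act}. If $\xi_1,\xi_2\in\cT$, then
\[
\PP(\xi_1e_d)\cdot\nabla\xi_2-\PP(\xi_2e_d)\cdot\nabla\xi_1\in\cT .
\]
\end{lmm}
\begin{proof}
For the first claim, use Lemma~\ref{lem:crit} with $X_\delta=X_*+a(s)(0,\zeta_l)$ and $g_\delta=\partial_tX_\delta$, where $a(0)=0$, $a'\in\Cc((0,1))$, and $a(1)$ is arbitrary.

For the second claim, let $z_j=\PP(\xi_je_d)$ and $a_1,a_2\in\Cc((0,1))$. Define $X_\delta=(u_\delta,\theta_\delta)$ by
\[
u_\delta=u_*+\sum_ja_j(s)z_j,\qquad\theta_\delta=\theta_*+\delta^{-1}\sum_ja_j'(s)\xi_j+\vartheta(s),
\]
where $\vartheta(0)=0$ and $\partial_s\vartheta=\sum_ja_j'(\tau\Delta\xi_j-u_\delta\cdot\nabla\xi_j)$. The terms of order $\delta^{-1}$ cancel in both equations, and
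\[
\cN(X_\delta)=\Big(0,\delta^{-2}\sum_ja_j''\xi_j\Big)+O(1).
\]
The integral $\int_0^\delta\|X_\delta\|_{m+1}\dd t$ has a finite limit that does not depend on $X_*$. Finally,
\[
X_\delta(\delta)=X_*+(0,\vartheta(1)),\qquad\vartheta(1)=-\Big(\int_0^1a_1a_2'\dd s\Big)(z_1\cdot\nabla\xi_2-z_2\cdot\nabla\xi_1).
\]
The last integral can take any real value, so Lemma~\ref{lem:crit} applies.
\end{proof}

\begin{prpstn}\label{prop:heat}
One has $\Cc(\cO_4)\subset\cT$.
\end{prpstn}
\begin{proof}
Consider the bilinear differential expression $\{\phi,\xi\}=\Upsilon\phi\cdot\nabla\Delta\xi-\Upsilon\xi\cdot\nabla\Delta\phi$. By Lemma~\ref{lem:br}, it belongs to $\cT$ whenever $\Delta\phi,\Delta\xi\in\cT$.

\paragraph{Step 1. Differentiating the Gaussians.} We have $\Upsilon q_j=e_j$, and $\Delta q_j$ is constant. Hence
\begin{equation}\label{eq:der}
\{\chi_6q_j,\phi\}=\Delta\partial_j\phi\quad\text{for }\phi\in\Cc(\cO_6).
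\end{equation}
Put $g_i=\chi_i\ee^{-|x|^2}$ for $i\in\{4,5\}$. By induction, $\Delta\partial^\alpha g_i\in\cT$ for every $\alpha$. Therefore $\{\partial^\alpha g_5,\partial^{\alpha'}g_4\}\in\cT$ for all $\alpha,\alpha'$.

On $\overline{\cO}_i$, the derivatives of $g_i$ span all products of $\ee^{-|x|^2}$ with polynomials. These products are dense in $C^\infty(\overline{\cO}_i)$. Since $g_4$ is supported in $\cO_5$, it follows that $\{\phi,\partial^{\alpha'}g_4\}\in\cT$ for every smooth $\phi$. Restricting to $\phi\in\Cc(\cO_4)$ and using density once more, we obtain
\begin{equation}\label{eq:allbr}
\{q,\phi\}\in\cT\quad\text{for all }\phi\in\Cc(\cO_4)\text{ and all polynomials }q .
\end{equation}

\paragraph{Step 2. Second derivatives.} Let $\phi\in\Cc(\cO_4)$. Taking $q=q_j$ in \eqref{eq:allbr} gives $\Delta\partial_j\phi\in\cT$. Next, let $S$ be a symmetric traceless $d\times d$ matrix. Choose a harmonic polynomial $q$ with $\partial_dq=-\frac12Sx\cdot x$; to find one, integrate in $x_d$ and add a suitable polynomial in $x'$. Then $\Upsilon q=Sx$ and $\{q,\phi\}=Sx\cdot\nabla\Delta\phi$. Consequently,
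\[
2S:\nabla^2\phi=\Delta\nabla\cdot(\phi\,Sx)-Sx\cdot\nabla\Delta\phi\in\cT .
\]

\paragraph{Step 3. The remaining directions.} Let $\Theta\in H^{-m}(\T^d)$ annihilate $\cT$. By Step 2, $\nabla^2\Theta=\kappa\,\mathrm{Id}$ in $\cO_4$ for some distribution $\kappa$. For $i\neq j$, we have $\partial_j\kappa=\partial_i(\partial_i\partial_j\Theta)=0$, so $\kappa$ is constant. Thus $\Theta$ agrees in $\cO_4$ with a linear combination of $1,x_1,\dots,x_d,|x|^2$. Testing with the last $d+2$ actuators gives $\int\chi_1\Theta^2=0$, whence $\Theta=0$ in $\cO_4$. The Hahn--Banach theorem yields the claim.
\end{proof}

\begin{prpstn}\label{prop:force}
The space $\cJ$ contains $\cV$. It also contains $\PP f$ for every $f\in\Cc(\cO_1;\R^d)$ that is orthogonal to all horizontal rigid motions.
\end{prpstn}
\begin{proof}
Let $v=\PP(\zeta e_d)$ with $\zeta\in\Cc(\cO_4)$.

\paragraph{Step 1. Vertical forces.} Take $a$ with $a(0)=0$, $a(1)=1$, and $a'\in\Cc((0,1))$. For $u_\delta=u_*+a(s)v$ and $\theta_\delta=\theta_*+\delta^{-1}a'(s)\zeta$,
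\[
\cN(X_\delta)=\big(0,\ \delta^{-2}a''\zeta+\delta^{-1}a'(u_\delta\cdot\nabla\zeta-\tau\Delta\zeta)\big)+O(1).
\]
The first term takes values in $\cJ$ by Proposition~\ref{prop:heat}. Lemma~\ref{lem:crit} gives $v\in\cK$. Hence $\cV\subset\cJ$.

\paragraph{Step 2. Quadratic terms.} Take $a\in\Cc((0,1))$ with $\int_0^1a^2=1$, and let
\[
X_\delta=X_*+\delta^{-1/2}a(s)v-B(v,v)\int_0^sa^2 .
\]
Then $\cN(X_\delta)=\delta^{-3/2}a'v+O(\delta^{-1/2})$. Step 1 and Lemma~\ref{lem:crit} give $-B(v,v)\in\cK$ for all $v\in\cV$.

\paragraph{Step 3. Stresses.} Let $R\in\Cc(\cO_1)$, and let $v_j,w_j$ be as in Lemma~\ref{lem:alg}. Since $B(v_j,v_j)\in\cV$,
\[
\mu^2B(v_j,v_j)-B(\mu v_j+\mu^{-1}w_j,\mu v_j+\mu^{-1}w_j)\in\cK\quad\text{for all }\mu>0 .
\]
Letting $\mu\to\infty$ gives $-B(v_j,w_j)-B(w_j,v_j)\in\cK$. By \eqref{eq:alg}, $\PP\nabla\cdot R\in\cK$. As $R$ is arbitrary, $\PP\nabla\cdot R\in\cJ$.

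Now let a divergence-free $\varphi\in H^{-m}$ annihilate all vector fields in $\cJ$. Then $D\varphi=0$ and $\varphi_d=0$ in $\cO_1$, so $\varphi$ is a horizontal rigid motion there. Thus $\langle\varphi,\PP f\rangle=0$ for $f$ as in the statement, and $\PP f\in\cJ$ by the Hahn--Banach theorem.
\end{proof}

\begin{thrm}\label{thm:K}
One has $\bH_0^m\subset\cK$.
\end{thrm}
\begin{proof}
We use the return method. Let $Z\in\bH_0^\infty$, $X_*\in\bH^\infty$, and $\varepsilon>0$. Take $Y,R,\zeta,\eta$ from Theorem~\ref{thm:inv} with $Y_0=X_*$, and put
\begin{gather*}
X_\delta=\delta^{-1}\oy(s)+Y(s),\\
g_\delta=\delta^{-2}\big(\partial_s\oy+B(\oy,\oy)\big)-\delta^{-1}\nu\Delta\oy+\delta^{-1}\cG(R,\zeta,\eta).
\end{gather*}
Then $\cN(X_\delta)-g_\delta=AY+B(Y,Y)=O(1)$. The fields $\partial_s\oy$ and $\Delta\oy$ take values in $\cV$, and $B(\oy,\oy)=\sum_ia_i^2B(y_{c_i},y_{c_i})$. By \eqref{eq:torque} and Propositions~\ref{prop:heat} and~\ref{prop:force}, $g_\delta$ takes values in $\cJ$. Moreover, $\int_0^\delta\|X_\delta\|_{m+1}\dd t\to\int_0^1\|\oy\|_{m+1}\dd s$, and this limit does not depend on $X_*$ or $\varepsilon$. Lemma~\ref{lem:crit} gives $Z\in\cK$, and $\cK$ is closed.
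\end{proof}

\subsection{Local exact controllability}\label{ss:loc}
Let $F$ and $\oX$ be as in Theorem~\ref{thm:exact}. In this subsection we allow an additional vertical force:
\begin{equation}\label{eq:ext}
\cN(X)=F+(\PP(\zeta e_d),\eta).
\end{equation}

\begin{lmm}\label{lem:step}
Let $k\geq0$ be an integer and $\sigma=(16k+20)^{-1}$. There is $C_k>0$ with the following property. Let $I=[t_0,t_0+3h]\subset[T_0,T]$, $h\leq1$, and $0<\delta\leq\ee^{-C_k/h}$. Suppose that $Y_0=X(t_0)-\oX(t_0)\in\bH_0^m$ and $\|Y_0\|_m\leq\delta$. Then there are $\zeta,\eta\in\Cc(\cO_4\times(t_0,t_0+3h))$ such that the solution to \eqref{eq:ext} exists on $I$ and
\[
\|(\zeta,\eta)\|_{C^k}+\sup_I\|X-\oX\|_m\leq\delta^{1/5},\qquad\|(X-\oX)(t_0+3h)\|_m\leq\delta^{1+\sigma}.
\]
\end{lmm}
\begin{proof}
Set
\[
\mu=\delta^{1/2-\sigma},\qquad\lambda=\delta^{-4\sigma},\qquad N=4k+5 .
\]
The letter $K$ denotes constants of the form $\ee^{C/h}$, where $C$ may depend on $k$ but not on $I$, $\delta$, or $Y_0$. Only finitely many derivatives of the functions below are used, and their number depends only on $k$ and $m$.

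\paragraph{Step 1. The linear control.} Put $\mathcal D=\partial_t+L$. Apply Theorem~\ref{thm:visc} on the middle third of $I$, and use no control on the other two thirds. This gives a solution to $\mathcal DY=\cG(R,\zeta_0,\eta)$ with $Y(t_0)=Y_0$ and $Y(t_0+3h)=0$. The derivatives of $R,\zeta_0,\eta$, and the norm of $Y$ in $C(I;\bH^m)\cap L^2(I;\bH^{m+1})$, are bounded by $K\delta$.

\paragraph{Step 2. Oscillations in place of the stress.} Apply Lemma~\ref{lem:alg} to $R(t)$ to obtain $w_j(t)$. Take $\kappa\in\Cc((t_0,t_0+3h))$ equal to one on the middle third, with $|\kappa^{(i)}|\leq C_ih^{-i}$. Define
\[
V_j=\mu\kappa v_j+\mu^{-1}w_j,\qquad V=\sqrt2\sum_{j=1}^J\cos(j\lambda t)V_j .
\]
Since $\delta\leq\mu^2$, the derivatives of $V_j$ are bounded by $K\mu$. Expanding the products of cosines gives
\[
LV+B(V,V)=\sum_jB(V_j,V_j)+S,\qquad S=\operatorname{Re}\sum_{n=1}^{2J}\ee^{\mathrm in\lambda t}S_n .
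\]
Here the $S_n$ are smooth, compactly supported in $(t_0,t_0+3h)$, and have derivatives bounded by $K\mu$. Let
\[
g=\cG(R,\zeta_0,\eta)+\partial_tV+\sum_j\Big(\mu^2\kappa^2B(v_j,v_j)+B(v_j,w_j)+B(w_j,v_j)\Big).
\]
By Lemma~\ref{lem:alg}, the stress cancels: $g=(\PP(\zeta e_d),\eta)$ for some $\zeta\in\Cc(\cO_4\times(t_0,t_0+3h))$. Moreover,
\[
\|(\zeta,\eta)\|_{C^k}\leq K\mu\lambda^{k+1}=K\delta^{1/4}.
\]

\paragraph{Step 3. A corrector.} Set
\[
Z=\operatorname{Re}\sum_{n=1}^{2J}\ee^{\mathrm in\lambda t}\sum_{l=0}^{N-1}\Big(\frac{\mathrm i}{n\lambda}\Big)^{l+1}\mathcal D^lS_n .
\]
It vanishes near both ends of $I$. When $\mathcal D$ is applied, the inner sum telescopes, and
\[
\mathcal DZ+S=\operatorname{Re}\sum_{n=1}^{2J}\ee^{\mathrm in\lambda t}\Big(\frac{\mathrm i}{n\lambda}\Big)^N\mathcal D^NS_n .
\]
Hence $\|Z\|_{m+1}\leq K\mu\lambda^{-1}$ and $\|\mathcal DZ+S\|_m\leq K\mu\lambda^{-N}=K\mu\delta$.

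\paragraph{Step 4. The remainder.} The function $\tilde X=\oX+Y+V+Z$ equals $X(t_0)$ at the left end of $I$ and $\oX(t_0+3h)$ at the right end. It satisfies $\cN(\tilde X)=F+g+E$, where
\[
E=\mu^{-2}\sum_jB(w_j,w_j)+(\mathcal DZ+S)+B(Y+Z,Y+Z)+B(V,Y+Z)+B(Y+Z,V).
\]
Since $\sigma\leq1/6$, the preceding bounds give
\[
\|E\|_{L^1(I;\bH^m)}\leq K\big(\mu^{-2}\delta^2+\mu\delta+\mu^2\lambda^{-1}\big)\leq K\delta^{1+2\sigma}.
\]
In addition, $\sup_I\|\tilde X-\oX\|_m+\int_I\|\tilde X-\oX\|_{m+1}\dd t\leq K\mu$. If $C_k$ is large, then $\delta\leq\ee^{-C_k/h}$ makes $K\delta^\sigma$ as small as we wish for each of the finitely many constants $K$ above. In particular, the exponential factor in Lemma~\ref{lem:stab} is bounded independently of $h$ and $\delta$. That lemma gives $\sup_I\|X-\tilde X\|_m\leq K\delta^{1+2\sigma}\leq\delta^{1+\sigma}$. The remaining assertion follows from $\mu\leq\delta^{1/4}$ and $\sigma\leq1/20$.
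\end{proof}

\begin{thrm}\label{thm:loc}
There is $\delta_0>0$ with the following property. If $X(T_0)-\oX(T_0)\in\bH_0^m$ has norm at most $\delta_0$, then there are $\zeta,\eta\in\Cc(\omega\times(T_0,T))$ for which the solution to \eqref{eq:ext} exists on $[T_0,T]$ and satisfies $X(T)=\oX(T)$.
\end{thrm}
\begin{proof}
Choose times $T_0<T_1<\cdots$ increasing to some $T_*<\min\{T,T_0+1\}$. For each $k\geq0$, let $\sigma$ and $C_k$ be as in Lemma~\ref{lem:step}. Divide $[T_k,T_{k+1})$ into consecutive intervals of lengths $3h_{k,n}$, where $h_{k,n}=h_{k,0}(1+\sigma)^{-n}$ and $n\geq0$. Put
\[
\delta_k=\min\{\ee^{-C_k/h_{k,0}},2^{-5k}\},\qquad\delta_{k,n}=\delta_k^{(1+\sigma)^n},
\]
so that $\delta_{k,n}\leq\ee^{-C_k/h_{k,n}}$ for all $n$.

Suppose that $\|(X-\oX)(T_k)\|_m\leq\delta_k$. The horizontal momentum is conserved by \eqref{eq:ext}, so Lemma~\ref{lem:step} applies successively on the first $n$ intervals. It reduces the distance to $\oX$ to at most $\delta_{k,n}$. Then use no control until time $T_{k+1}$. By Lemma~\ref{lem:stab}, for large $n$ the distance stays below $C\delta_{k,n}$, with $C$ independent of $n$. Choose $n$ so that $C\delta_{k,n}\leq\delta_{k+1}$. We have obtained controls in $\Cc(\cO_4\times(T_k,T_{k+1}))$ such that
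\[
\|(\zeta,\eta)\|_{C^k}\leq2^{-k},\qquad\sup_{[T_k,T_{k+1}]}\|X-\oX\|_m\leq2^{-k},\qquad\|(X-\oX)(T_{k+1})\|_m\leq\delta_{k+1}.
\]
Concatenate these controls over all $k$, and extend them by zero for $t\geq T_*$. Every derivative tends to zero as $t\uparrow T_*$, so the resulting controls are smooth. The solution stays bounded in $\bH^m$ and satisfies $X(T_*)=\oX(T_*)$. By uniqueness, $X=\oX$ on $[T_*,T]$.
\end{proof}

\subsection{Conclusion of Theorems~\ref{thm:approx} and~\ref{thm:exact}}\label{ss:end}
\paragraph{Proof of Theorem~\ref{thm:approx}.} By density, we may assume that $X_T$ is smooth. We show that the accuracy $\varepsilon$ can then be reached in $\bH^m$. Apply Lemma~\ref{lem:stab} to the constant function $\tilde X=X_T$, with $f=F$ and $E_2=-F$. It gives $\varepsilon_0,h_0>0$ such that the following holds for every $t\in[0,T)$. An uncontrolled solution that lies within $\varepsilon_0$ of $X_T$ at time $t$ exists until $\min\{t+h_0,T\}$, and it stays within $\varepsilon$ of $X_T$ during that time.

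First use no control for a short time, after which the state lies in $\bH^m$. The horizontal momentum is conserved, so Theorem~\ref{thm:K} allows us to steer the state admissibly into the $\varepsilon_0$-neighborhood of $X_T$ before time $T$. Then switch the control off for the time $h_0$, or until $T$ if that comes first. If $T$ has not been reached, repeat these two operations. After finitely many repetitions, we obtain a solution on $[0,T]$ with a control of the form \eqref{eq:fd} and with $\|X(T)-X_T\|_m<\varepsilon$. \qed

\paragraph{Proof of Theorem~\ref{thm:exact}.} The preceding proof, applied on $[0,T_0]$ with the smooth target $\oX(T_0)$, gives a control for which $\|(X-\oX)(T_0)\|_m\leq\delta_0$. On $[T_0,T]$, use the controls from Theorem~\ref{thm:loc}. Altogether, $X=(u,\theta)$ solves \eqref{eq:ext} with some $\zeta,\eta\in\Cc(\omega\times(0,T))$, and $X(T)=\oX(T)$. All forces are smooth, so $u$ is smooth for $t>0$.

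It remains to absorb the vertical force into the temperature. The pair $(u,\theta+\zeta)$ has the same initial and final values as $X$, and it solves \eqref{eq:B} with the single control
\[
\eta+\partial_t\zeta-\tau\Delta\zeta+u\cdot\nabla\zeta\in\Cc(\omega\times(0,T)).
\]
This completes the proof. \qed

\end{document}
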